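\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\e}{\varepsilon}
\newcommand{\OO}{\mathrm{O}}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\begin{document}

\title[Real analytic singular Riemannian foliations]{Singular Riemannian foliations with closed leaves are real analytic}
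\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a singular Riemannian foliation with closed leaves on a complete manifold becomes real analytic after an arbitrarily small change of the metric, and that its analytic structure is unique. The main ingredient is a coherence theorem, obtained by averaging, for the tensors which project to the leaf space.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

We study the passage from smooth to real analytic regularity for decompositions of a manifold into equidistant leaves.

Whitney showed that a smooth manifold has a compatible analytic structure, and by the embedding theorem of Morrey and Grauert \cite{Gr} this structure is unique up to diffeomorphism. The corresponding question for manifolds with symmetries is a form of Hilbert's fifth problem. For actions of compact groups, existence and uniqueness are due to Palais and to Matumoto and Shiota \cite{Pa,MS}. Existence was extended to proper actions by Illman \cite{Il}, and to proper Lie groupoids by Mart\'inez Torres \cite{MT}. The last result also covers regular foliations with proper holonomy groupoid.

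Orbit decompositions have a metric generalisation in which no symmetries are given. A \emph{singular Riemannian foliation} $\cF$ of $(M,g)$ is a partition into connected immersed submanifolds, the leaves, with two properties \cite{Mo}: the smooth vector fields tangent to all leaves span the tangent spaces of each leaf, and a geodesic orthogonal to one leaf is orthogonal to every leaf it meets. A metric with the second property is called \emph{adapted} to $\cF$. Examples include isoparametric foliations and the leaf closures of Riemannian foliations. Many examples, such as the octonionic Hopf foliation of $\R^{16}$ and most Clifford foliations \cite{Ra}, have slices which are not orbit decompositions of representations. These do not come from any proper action or proper groupoid.

Beyond the homogeneous and the regular cases, analyticity has been obtained for special ambient spaces. Lytchak and Radeschi proved that foliations with closed leaves of round spheres are algebraic \cite{LR}, and Lin, Mendes and Radeschi extended this to compact normal homogeneous spaces \cite{LMR}. On a general manifold the available results are smooth ones. Mendes and Radeschi proved a slice theorem and described the smooth basic functions \cite{MR}. Recently de Melo, Ribeiro dos Santos and Struchiner characterised the foliations of compact manifolds with compact leaves as those given by the fibres of a smooth map to a Euclidean space \cite{MSS}. By \cite{LR,MR} each leaf has a neighbourhood with an algebraic transverse model. The problem left open is whether these models can be assembled into an analytic foliation with an analytic adapted metric. We solve it. All manifolds are second countable, and $M$ is connected.

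\begin{theo}\label{thm:main}
Let $\cF$ be a singular Riemannian foliation with closed leaves of a complete manifold $(M,g)$. Then $M$ has a compatible real analytic structure such that:
\begin{enumerate}
\item every leaf is an analytic submanifold;
\item for each $\e>0$ there is an analytic metric $g'$ adapted to $\cF$ with $(1-\e)g\le g'\le(1+\e)g$.
\end{enumerate}
If $M$ is compact, then $g'$ can be taken arbitrarily $C^\infty$-close to $g$.
\end{theo}

A diffeomorphism is called \emph{foliated} if it permutes the leaves.

\begin{theo}\label{thm:unique}
Let $\cF$ be as in Theorem \ref{thm:main}. Consider two compatible analytic structures on $M$, each with analytic leaves and with some complete analytic adapted metric. Then there is a foliated diffeomorphism which is analytic from the first structure to the second, and which is isotopic to the identity through foliated diffeomorphisms. If $M$ is compact, it can be taken arbitrarily $C^\infty$-close to the identity.
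\end{theo}

In particular, on a compact manifold an open condition on the metric, such as positive sectional curvature, can be kept while the metric and the foliation are made analytic. The proof also gives a global counterpart of the theorem of Lytchak and Radeschi:

\begin{corollary}\label{cor:map}
For the analytic structure of Theorem \ref{thm:main}, the leaves are the non-empty fibres of an analytic map $M\to\R^N$. This map identifies $M/\cF$ with a closed subanalytic subset of $\R^N$.
\end{corollary}

We now outline the argument. As in the theory of compact transformation groups (see for instance \cite{Da}), we attach tubular neighbourhoods of the strata one at a time, beginning with the most singular. A tube is attached by a normal exponential map. For the attaching map to be analytic we need an analytic adapted metric on the part already constructed.

For a compact group such a metric is produced by averaging. For a foliation one can average functions over the leaves, but not tensors. We use instead that being adapted is a linear condition on the inverse of the metric, a point of view which also appears in \cite{NS}. The transverse parts of the solutions form a sheaf on the leaf space, and our key step is to show that this sheaf is coherent (Proposition \ref{pro:coherent}). The difficulty is that a solution defined near a real leaf must be compared with polynomial solutions, which are constrained at complex points far from that leaf. Two averages make the comparison possible: one over an orthogonal group, which does not preserve the foliation, and one over the leaves. Once coherence is known, Cartan's theorems on a complexification of the leaf space provide the metrics. The same argument provides analytic vector fields whose flows give Theorem \ref{thm:unique}.

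Section \ref{sec:charts} introduces standard charts and projectable tensors. Section \ref{sec:models} proves the coherence theorem. Section \ref{sec:approx} deduces our main technical result, the approximation Theorem \ref{thm:approx}. Theorems \ref{thm:main} and \ref{thm:unique} are proved in Section \ref{sec:proof}.

\section{Standard charts and projectable tensors}\label{sec:charts}

In this section we recall the local structure of $\cF$ and describe its adapted metrics by a linear condition. Throughout, $(M,g,\cF)$ is as in Theorem \ref{thm:main}. The leaves are equidistant, so $X=M/\cF$ is a locally compact metric space, and the projection $\sigma:M\to X$ is open. Unions of leaves are called \emph{saturated}, and functions constant on the leaves are called \emph{basic}.

\subsection{Linear models}
Let $\cE^0$ be a singular Riemannian foliation with compact leaves of a Euclidean vector space $V$, with $\{0\}$ as a leaf. Let $G\subset\OO(V)$ permute its leaves and act on $V/\cE^0$ through a finite group. The partition $\cE$ of $V$ into the sets $G\ell$, $\ell\in\cE^0$, is called a \emph{linear model}. Its members are again called leaves. They are equidistant and are permuted by homotheties. We write $\OO(\cE)$ for the group of linear isometries preserving each leaf, $V^\e$ for the open $\e$-ball, $R$ for $\R[V]$, and $B\subset R$ for the algebra of basic polynomials.

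We shall use the following results.
\begin{enumerate}[(M1)]
\item (\cite{LR}, \cite[Section 3.1]{MR}) The algebra $B$ has finitely many homogeneous generators $\rho_1,\dots,\rho_k$. The leaves are the non-empty fibres of the proper map $\rho=(\rho_i):V\to\R^k$. Taking mean values over the leaves defines an operator $\Av$ which maps $R$ onto $B$.
\item (\cite[Theorem B and Section 3.1]{MR}) Every smooth basic function on $V$ is of the form $h\circ\rho$ with $h$ smooth.
\item (\cite[Theorem A and its proof]{MR}) Fix a complete adapted metric on $M$, a leaf $L$ and a point $p\in L$, and put $V=\nu_pL$. There are a linear model $\cE$ on $V$, a smooth reduction $P$ of the orthonormal frame bundle of $\nu L$ to $\OO(\cE)$ containing $\mathrm{id}_V$, and $\e>0$ with the following properties. The map $\exp$ is a diffeomorphism from $\nu^\e L$ onto a saturated open set. For $u,u'\in P$ and $v,v'\in V^\e$, the points $\exp(uv)$ and $\exp(u'v')$ lie in the same leaf if and only if $v$ and $v'$ do.
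\end{enumerate}
By (M3) there are smooth basic partitions of unity.

\begin{definition}
A \emph{standard chart centred at $p$} is a diffeomorphism from a neighbourhood of $p$ onto $D\times V^\e$ which sends $p$ to $(0,0)$. Here $D$ is a Euclidean ball, $V$ carries a linear model, and we require that two points lie in the same leaf exactly when their $V$-components do. A compatible analytic structure on a saturated open set is \emph{adapted} if each of its points is the centre of an analytic standard chart.
\end{definition}

Smooth standard charts exist by (M3). The structures which occur in Theorem \ref{thm:unique} have analytic ones:

\begin{lemma}\label{lem:naive}
A compatible analytic structure on $M$ with analytic leaves and a complete analytic adapted metric is adapted.
\end{lemma}

\begin{proof}
Apply (M3) to the analytic metric. It is enough to show that $P$ is an analytic subbundle of the orthonormal frame bundle. For a leaf $\ell\subset V^\e$, the set $P\ell\subset\nu L$ corresponds under $\exp$ to a leaf. It is therefore an analytic submanifold, and it projects to $L$ by a proper submersion. For a frame $u$ at $y$ and $f\in R$, let $\mu_\ell(u)(f)$ be the mean of $f$ over $u^{-1}(P\ell\cap\nu_yL)$. This is analytic in $u$ and constant on $P$.

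The subgroup of $\OO(V)$ fixing all the functionals $\mu_\ell(\mathrm{id}_V)$ is $\OO(\cE)$. By the descending chain condition for compact Lie groups, finitely many leaves and the polynomials of bounded degree suffice for this. We get an equivariant analytic map $\mu$ from the frame bundle onto an orbit $\OO(V)/\OO(\cE)$ of a finite dimensional representation. It is a submersion, and $P$ is one of its fibres.
\end{proof}

\subsection{Equivalent normal vectors}
If a smooth basic function vanishes to order $j\ge1$ along a leaf $L$, then its $j$-th derivative is a homogeneous polynomial on each fibre of $TM|_L/TL$. We call two vectors of this bundle \emph{equivalent}, $v\approx v'$, if all such polynomials take the same value on them. This relation does not involve a metric.

In a linear model the leading terms at $0$ of basic functions are exactly the homogeneous basic polynomials. So in the notation of (M3), $uv\approx u'v'$ if and only if $v$ and $v'$ lie in the same leaf of $\cE$. The same description holds along $D\times\{0\}$ in any standard chart.

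Equifocality \cite[Proposition 4.3]{LT} now reads as follows: for a complete adapted metric, two geodesics orthogonal to the leaves which have equivalent initial velocities lie in the same leaf, with equivalent velocities, at all times.

\subsection{Projectable tensors}
Let $r\in\{1,2\}$.

\begin{definition}
A smooth section $A$ of $\Sym^rTM$ over a saturated open set is \emph{projectable} if $A(df_1,\dots,df_r)$ is basic for all smooth basic functions $f_i$.
\end{definition}

We write $A(d\rho)$ for the family of the $\kappa=k^r$ functions $A(d\rho_{i_1},\dots,d\rho_{i_r})$. By (M2) and the chain rule, projectability can be tested on $A(d\rho)$ in standard charts.

Let $|A|(p)$ be the maximum of $|A(\xi,\dots,\xi)|$ over the covectors $\xi$ at $p$ of $g$-norm at most one. Let $|A|_\perp(p)$ be the maximum over those which are conormal to the leaf. The conormal vectors form a closed subset of $T^*M$, so $|A|_\perp$ is upper semicontinuous.

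\begin{lemma}\label{lem:proj}
\quad
\begin{enumerate}
\item If $A$ is projectable, then $|A|_\perp$ is basic. If $A$ vanishes on the differentials of basic functions, then $|A|_\perp=0$.
\item A complete metric $g'$ on $M$ is adapted if and only if the dual metric $g'^{-1}\in\Gamma(\Sym^2TM)$ is projectable.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f=\frac12\dist(\cdot,L)^2$, which is smooth and basic near the leaf $L$. For $v\in\nu L$ with dual covector $v^\flat$,
\[A(v^\flat,\dots,v^\flat)=\lim_{t\to0}t^{-r}A(df,\dots,df)(\exp tv).\]
Together with (M3) this gives (1).

Suppose that $g'$ is adapted, and apply (M3) to it. The differential of a basic function, read in a frame $u\in P$, does not depend on $u$. Thus $g'^{-1}$ is projectable.

For the converse (compare \cite[Section 2]{Al}), let $M_{\rm reg}$ be the union of the leaves of maximal dimension. It is open, and its complement is a locally finite union of submanifolds of codimension at least two \cite{Mo}. In a standard chart the $d\rho_i$ span the conormal spaces on the dense open set where $\rho$ has maximal rank. Hence $g'$ is bundle-like on a dense subset of $M_{\rm reg}$, and by continuity on all of it.

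We claim that the $g'$-distance $d'$ to any leaf $L$ is basic. Let $p,p'$ lie in the same leaf of $M_{\rm reg}$, and let $\lambda>d'(p)$. By general position there is a $\lambda$-Lipschitz path $c:[0,1]\to M$ from $p$ to $L$ with $c([0,1))\subset M_{\rm reg}$. Consider the $\lambda$-Lipschitz paths $c'$ on intervals $[0,t]$ with $c'(0)=p'$ and $\sigma c'=\sigma c$. If $t<1$, such a path can be prolonged: holonomy identifies the local quotients at $c(t)$ and $c'(t)$ isometrically, and we take a horizontal lift. An increasing union of such paths extends to the closed interval by completeness. So one of them is defined on $[0,1]$, and $d'(p')\le\lambda$. This proves the claim on $M_{\rm reg}$. By continuity $d'$ is invariant under the flows of all vector fields tangent to the leaves, so it is basic.

It follows that a short geodesic segment orthogonal to a leaf at one end minimises the distance between the leaves through its ends. It is therefore orthogonal to the leaf at the other end. Thus the set of times at which a geodesic is orthogonal to the leaves is open. It is also closed.
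\end{proof}

\section{Coherence of the sheaf of projectable tensors}\label{sec:models}

We now fix a saturated open set $U$ with an adapted analytic structure. Our aim is to describe its analytic basic functions and projectable tensors by polynomial data.

Let $\cA$ be the sheaf of analytic basic functions on $\sigma(U)$, and let $\m_x$ be the maximal ideal of $\cA_x$. For an open set $O\subset\sigma(U)$, let $\cT(O)$ consist of the maps of sheaves $\beta:\cA^r|_O\to\cA|_O$ which have a \emph{lift} near every point of $\sigma^{-1}(O)$. By a lift we mean an analytic section $A$ of $\Sym^rTM$ with
\[\beta(f_1,\dots,f_r)=A(df_1,\dots,df_r)\]
wherever both sides are defined. Then $\cT$ is a sheaf of $\cA$-modules. The same definitions apply to a linear model, whose leaf space we identify with $\rho(V)$.

If a basic function is analytic near one point of a leaf of $U$, then it is analytic near all of them. Indeed, the set of such points is open in the leaf, and translation along $D$ in a standard chart shows that it is closed. The same argument applies to the existence of lifts. Consequently an analytic standard chart identifies $\cA$ and $\cT$ over its image in $X$ with the corresponding sheaves of its model over $\rho(V^\e)$. For the rest of the section we work in a linear model $(V,\cE)$.

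\subsection{Slices of a linear model}
Let $L$ be the leaf through $p\in V$. It is both a smooth submanifold and an algebraic set, hence an analytic submanifold \cite[Proposition 8.1.8]{BCR}. Put $W=\nu_pL$ and $\rho^W(w)=\rho(p+w)$, and let $G'\subset\OO(W)$ be the stabiliser of $\rho^W$. For $y\in L$ let $\Pi_y$ be the orthogonal projection onto $\nu_yL$, and set
\[\omega(y)=\bigl(\Pi_y,\ z\mapsto\rho(y+\Pi_yz)\bigr).\]
This is an analytic map from $L$ to a finite dimensional representation of $\OO(V)$. For $\gamma\in\OO(V)$, the equation $\gamma\,\omega(p)=\omega(y)$ means that
\begin{equation}\label{eq:frame}
\gamma W=\nu_yL,\qquad \rho(y+\gamma w)=\rho^W(w)\quad\text{for all }w\in W.
\end{equation}
In particular the stabiliser of $\omega(p)$ is $G'\times\OO(W^\perp)$.

\begin{lemma}\label{lem:slice}
The set $\omega(L)$ lies in one orbit of $\OO(V)$. For small $\e$, the level sets of $\rho^W$ on $W^\e$ are the leaves of a linear model. Every point $p\in V$ is the centre of an analytic standard chart with this model.
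\end{lemma}

\begin{proof}
Apply (M3) to $\cE^0$ and the component $L^0$ of $L$ through $p$. We get a model $\cE'$ on $W$ and a bundle of frames $P$. These frames solve \eqref{eq:frame} for $y\in L^0$. Translating them by $G$ gives the first assertion.

The level sets of $\rho^W$ on $W^\e$ are finite unions of components of leaves of $\cE'$. So the compact group $G'$ permutes these components, and its identity component preserves each of them. We must show that $G'$ is transitive on the components of each level set. Suppose that $\rho^W(w)=\rho^W(w')$. Some $\gamma\in G$ sends $p+w$ into the $\cE^0$-leaf of $p+w'$, and for small $\e$ it preserves $L^0$. If $u\in P$ is a frame at $\gamma p$, then $u^{-1}\gamma|_W$ belongs to $G'$ and sends $w$ into the $\cE'$-leaf of $w'$. Finally $\OO(\cE')\subset G'$ is transitive on the components of that leaf.

The orbit map is an analytic submersion, so \eqref{eq:frame} has an analytic solution $\gamma(y)$ near each point of $L$. Near $p$, the map $(y,w)\mapsto y+\gamma(y)w$ is the inverse of the required chart.
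\end{proof}

\subsection{Analytic basic functions}
Let $Z\subset\R^k$ be the real analytic space defined by the ideal of polynomial relations among the $\rho_i$. For representations the next lemma is due to Luna \cite{Lu}.

\begin{lemma}\label{lem:luna}
For $x\in\rho(V)$, composition with $\rho$ is an isomorphism $\mathcal O_{Z,x}\to\cA_x$. In particular $\cA_x$ is Noetherian and flat over $B$.
\end{lemma}

\begin{proof}
The ring $B\otimes\C$ is normal. Indeed, a fraction $a/b$ which is integral over it is a polynomial $c$, and $a=bc$ gives $a=b\Av(c)$. Hence the associated complex variety $Z_\C$ is analytically irreducible at $x$. For $p\in\rho^{-1}(x)$ the germ $\rho:(V\otimes\C,p)\to(Z_\C,x)$ has generic rank $\dim Z_\C$. This gives injectivity.

For such a germ, Gabrielov's theorem \cite{Ga} states that a convergent series of the form $\hat h\circ\rho$ with $\hat h$ formal is also of the form $h\circ\rho$ with $h$ convergent. By (M2) it applies to every $f\in\cA_x$, and we may take $h$ real. Since $f$ and $h\circ\rho$ are basic and agree near $p$, they agree near the whole leaf.
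\end{proof}

Sorting the monomials of $h$ by weighted degree, we see that the $\m_0$-adic topology of $\cA_0$ is the one defined by the order of vanishing at $0\in V$.

\subsection{The coherence theorem}
Consider the $R$-linear map
\[\Delta:R\otimes\Sym^rV\to R^\kappa,\qquad \Delta(A)=A(d\rho),\]
and the finitely generated $B$-module $T=B^\kappa\cap\operatorname{im}\Delta$. Evaluation on the $\rho_i$ embeds $\cT$ in $\cA^\kappa$, by Lemma \ref{lem:luna}, and the elements of $T$ are global sections of $\cT$.

\begin{proposition}\label{pro:coherent}
For every $x\in\rho(V)$ we have $\cT_x=\cA_xT$. Hence $\cT$ is coherent.
\end{proposition}

\begin{proof}
\emph{Step 1: the origin.} Let $b=A(d\rho)\in\cT_0$, and let $A_j$ be the homogeneous Taylor terms of $A$. The homogeneous terms of a basic function are basic, so $A_j(d\rho)\in T$. The series $\sum_jA_j(d\rho)$ converges to $b$ in the $\m_0$-adic topology. Submodules of $\cA_0^\kappa$ are closed by Krull's theorem, so $b\in\cA_0T$.

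\emph{Step 2: lifts with polynomial dependence along the leaf.} Let $L=\rho^{-1}(x)$ be any leaf. Let $R'$ be the ring of germs along $L$ generated by $R$ and $\cA_x$. We claim that every $b\in\cT_x$ has a lift with coefficients in $R'$.

The function $f=\frac12\dist(\cdot,L)^2$ is analytic and basic near $L$, so $f=h\circ\rho$ with $h$ analytic. The nearest point projection onto $L$ is
\[\pi(z)=z-\nabla f(z)=z-\sum_i(\partial_ih)(\rho(z))\,\nabla\rho_i(z),\]
and thus its components lie in $R'$. For $y\in L$,
\[\Pi_y=\operatorname{Hess}f(y)=\sum_{i,j}\partial_i\partial_jh(x)\,\nabla\rho_i(y)\otimes\nabla\rho_j(y)+\sum_i\partial_ih(x)\operatorname{Hess}\rho_i(y).\]
So $\omega$ is the restriction to $L$ of a polynomial map, and $\omega\circ\pi$ has components in $R'$.

By Lemma \ref{lem:slice}, restriction to $p+W$ identifies $\cA_x$ and $\cT_x$ with the stalks at the origin for the model on $W$. By Step 1 for that model, we may assume that $b$ restricts to $C(d\rho^W)$ for a projectable polynomial tensor $C$ on $W$. Averaging over $G'$ does not change $C(d\rho^W)$, so we take $C$ invariant. Then
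\[\lambda:z\mapsto C(\Pi_pz)\in\Sym^rW\subset\Sym^rV\]
is a vector in a finite dimensional representation of $\OO(V)$, and it is fixed by the stabiliser of $\omega(p)$.

There is an $\OO(V)$-equivariant polynomial map $\Psi$ with $\Psi(\omega(p))=\lambda$. Indeed, the values at $\omega(p)$ of equivariant polynomial maps form a linear subspace. Its closure contains $\lambda$, because we can approximate the map $\gamma\,\omega(p)\mapsto\gamma\lambda$ on the orbit by polynomials and average over $\OO(V)$. Define
\[A(z)=\Psi\bigl(\omega(\pi(z))\bigr)\bigl(z-\pi(z)\bigr).\]
This tensor has coefficients in $R'$. At $z=y+\gamma w$, with $\gamma$ as in \eqref{eq:frame}, it equals $\gamma C(w)$. Differentiating \eqref{eq:frame} in $w$ gives $A(d\rho)(z)=C(d\rho^W)(w)=b(z)$. The claim follows.

\emph{Step 3: the map $R\otimes_B\cA_x\to R'$ is injective.} Suppose that $\sum a_if_i=0$ near $L$, with $a_i\in\cA_x$ and $f_i\in R$. Let $\Gamma$ be the matrix with entries $\Av(f_if_j)\in B$. Multiplying the relation by $f_j$ and averaging over nearby leaves gives $\Gamma a=0$. By flatness, $a$ is an $\cA_x$-linear combination of vectors $c$ with entries in $B$ and $\Gamma c=0$. For each of these
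\[\Av\Bigl(\bigl(\textstyle\sum c_if_i\bigr)^2\Bigr)=c^{\,t}\,\Gamma c=0,\]
so $\sum c_if_i=0$ in $R$. Therefore $\sum f_i\otimes a_i=0$.

\emph{Step 4: conclusion.} Tensoring the exact sequence $0\to T\to B^\kappa\to\operatorname{coker}\Delta$ with the flat module $\cA_x$ gives an exact sequence
\[0\to T\otimes_B\cA_x\to\cA_x^\kappa\to(\operatorname{coker}\Delta)\otimes_B\cA_x.\]
By Step 3 the last term is the cokernel of $\Delta$ over $R'$. By Step 2 every $b\in\cT_x$ maps to zero in it.
\end{proof}

\section{Analytic approximation of projectable tensors}\label{sec:approx}

In this section we complexify the leaf space and use Proposition \ref{pro:coherent} to construct global analytic projectable tensors. We keep the notation $U,\cA,\cT$.

\begin{lemma}\label{lem:thick}
The space $\sigma(U)$ is a closed subset of a finite dimensional, Hausdorff, second countable real analytic space whose structure sheaf restricts to $\cA$.
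\end{lemma}

\begin{proof}
This is the gluing argument of Whitney and Bruhat \cite{WB}. By Lemma \ref{lem:luna}, $\sigma(U)$ is covered by open sets $X_i$ which are closed in real analytic spaces $Z_i$ of dimension at most $\dim M$, with $\mathcal O_{Z_i}|_{X_i}=\cA|_{X_i}$. We may assume that there is a countable, locally finite cover by compact sets $K_i\subset X_i$.

The coordinates of $Z_j$ are sections of $\cA$, so they extend to a neighbourhood of $K_i\cap K_j$ in $Z_i$. They define isomorphisms $\varphi_{ji}=\varphi_{ij}^{-1}$ between neighbourhoods of $K_i\cap K_j$ in $Z_i$ and in $Z_j$. These induce the identity on $X$ and on $\cA$, and they satisfy the cocycle identity near triple intersections. For $i\ne j$ choose compact neighbourhoods $D_{ji}\subset Z_i$ of $K_i\cap K_j$ in the domain of $\varphi_{ji}$, with $\varphi_{ji}(D_{ji})=D_{ij}$ and $D_{ji}\cap X_i\subset X_j$. Take them empty if $K_i\cap K_j=\emptyset$.

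For compact neighbourhoods $N_i$ of $K_i$ in $Z_i$, relate $y\in N_i\cap D_{ji}$ to $\varphi_{ji}(y)$ whenever the latter lies in $N_j$, and relate each point to itself. This relation is closed. As the neighbourhoods shrink, the compact set of points of $N_i$ related to $N_j$ decreases to $K_i\cap K_j$. Likewise, the set of points related to both $N_j$ and $N_l$ decreases to $K_i\cap K_j\cap K_l$. So for small neighbourhoods the first set lies in the interior of $D_{ji}$, and the relation is transitive. Each index occurs in only finitely many of these conditions. On the disjoint union of the interiors of the $N_i$ we now have an open equivalence relation with closed graph. The quotient is the required space.
\end{proof}

Let $Y$ be a closed subset of a real analytic space as in the lemma, with the restricted structure sheaf, and let $\cS$ be a coherent sheaf on $Y$. A coherent sheaf on a closed subset extends to a neighbourhood \cite{Ca}, and a real analytic space has a basis of Stein neighbourhoods in its complexification (\cite{Gr}, \cite[Chapter III]{GMT}). Thus $Y$ is closed in a Stein space $\widetilde Y$ to which $\cS\otimes\C$ extends coherently. By Cartan's Theorem A, after taking real and imaginary parts, $\cS$ is generated by its global sections. Moreover $\widetilde Y$ has a proper injective holomorphic map to some complex affine space \cite{Na}. So there is a proper injective analytic map
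\begin{equation}\label{eq:Phi}
\Phi:Y\to\R^N.
\end{equation}

The following lemma takes the place of analytic partitions of unity.

\begin{lemma}\label{lem:convex}
Let $\delta>0$. For each $x\in Y$ let $e_x\ge0$ be a convex function on $\cS_x/\m_x\cS_x$ with $\inf e_x<\delta$. Suppose that $e(s):x\mapsto e_x(s)$ is upper semicontinuous for every local section $s$. Then $\cS$ has a global section $s$ with $e(s)<2\delta$.
\end{lemma}

\begin{proof}
Choose countably many holomorphic sections over $\widetilde Y$ with real parts $s_i$ on $Y$, such that the open sets $\{e(s_i)<\delta\}$ cover $Y$. The functions $e(s_i)$ are locally bounded. After adding to $\Phi$ a sufficiently fast growing entire function of $|\Phi|^2$ as a new component, we have $e(s_i)\le C_i+|\Phi|$ for constants $C_i$.

Cover $\Phi(Y)$ by a locally finite family of open balls, indexed by $j\ge1$, with centres $c_j$ and radii $r_j\le1$. After relabelling the sections, with repetitions allowed, we can arrange that $e(s_j)<\delta$ where $|\Phi-c_j|<2r_j$. Put
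\[a_j=\exp\Bigl(t_j\bigl(r_j^2-\textstyle\sum_l(\Phi_l-c_{j,l})^2\bigr)\Bigr),\qquad t_j>0.\]
Where $|\Phi-c_j|\ge2r_j$ we have $a_j\le\exp(-\frac34t_j|\Phi-c_j|^2)$. So for large $t_j$ we have $a_je(s_j)\le2^{-j}\delta$ there.

Now cover $Y$ by countably many small open subsets of $\widetilde Y$. On each of them we may assume that $\Phi$ is holomorphic and bounded, and that our sections are combinations of finitely many fixed sections with bounded holomorphic coefficients. On each of them $|a_j|\le e^{-t_j}$ for all but finitely many $j$, because the centres leave every bounded set. By a diagonal choice of large $t_j$, the series $a=\sum a_j$ and the coefficient series of $\sum a_js_j$ converge uniformly on each of these complex open sets. Since $a\ge1$ on $Y$, we get a section $s=a^{-1}\sum a_js_j$ of $\cS$. By convexity,
\[e(s)\le a^{-1}\sum_ja_j\,e(s_j)<\delta+\sum_j2^{-j}\delta\le2\delta.\qedhere\]
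\end{proof}

\begin{theo}\label{thm:approx}
Let $U$ be a saturated open set with an adapted analytic structure, and let $A$ be a smooth projectable section of $\Sym^rTM$ over $U$, with $r\in\{1,2\}$. Then:
\begin{enumerate}
\item for each $\e>0$ there is an analytic projectable section $A'$ with $|A'-A|<\e$ on $U$;
\item $A$ is a limit of analytic projectable sections in the $C^\infty$-topology over compact sets.
\end{enumerate}
\end{theo}

\begin{proof}
Let $\cI$ be the sheaf on $U$ of analytic sections of $\Sym^rTM$ which vanish on the differentials of basic functions. In a standard chart it is the kernel of $C\mapsto C(d\rho)$, so it is coherent. Local lifts of a section $\beta\in\cT(O)$ differ by sections of $\cI$. By Cartan's Theorem B on the manifold $\sigma^{-1}(O)$, there is a lift $A_\beta$ defined on all of it. Such a lift is projectable.

To prove (1), let $e_x(\beta)$ be the value of $|A_\beta-A|_\perp$ on the leaf $x$. By Lemma \ref{lem:proj}(1) it is well defined and independent of the lift. It depends only on the class of $\beta$ modulo $\m_x\cT_x$, it is convex in that class, and it is upper semicontinuous in $x$. It also takes the value $0$. To see this, take an analytic standard chart centred at $p\in\sigma^{-1}(x)$, and let $A_0$ be the constant tensor given by the projection of $A(p)$ to $\Sym^rV$. The entries of $A_0(d\rho)$ are homogeneous Taylor terms of the basic functions $A(d\rho)$. So $A_0$ defines an element of $\cT_x$, and $e_x$ vanishes on it.

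Lemma \ref{lem:convex} now gives a global section $\beta$ of $\cT$ with $|A_\beta-A|_\perp<\e/2$. We apply the lemma again, to the sheaf $\cI$ on $U$ and the functions $e_p(s)=|A_\beta+s-A|(p)$. In a standard chart centred at $p$, every constant tensor with a factor tangent to $D$ belongs to $\cI$. So $\inf e_p\le|A_\beta-A|_\perp(p)<\e/2$. If $s$ is the resulting section, then $A'=A_\beta+s$ proves (1).

To prove (2), let $\cP$ be the closure of the space of analytic projectable sections. We use three results from \cite[Chapters II and VI]{Ma}:
\begin{itemize}
\item the ring of smooth germs is flat over the ring of analytic germs;
\item a submodule of $C^\infty(\Omega)^\kappa$ generated by finitely many analytic maps is closed;
\item (Whitney) a map lies in the closure of a submodule of $C^\infty(\Omega)^\kappa$ if at each point its Taylor series is that of some element of the submodule.
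\end{itemize}

First, $\cP$ is a module over the smooth basic functions. Indeed, fix a compact subset of $\sigma(U)$. By adding to the map \eqref{eq:Phi} global generators of finitely many ideals $\m_x$, we can arrange that near each point of this set the local generators $\rho_i$ are analytic functions of $\Phi$. By (M2) and a partition of unity in $\R^N$, a smooth basic function equals $F\circ\Phi$ near the compact set, with $F$ smooth. We then approximate $F$ by polynomials.

Second, $\cP$ contains every smooth section which vanishes on the differentials of basic functions. By flatness such a section is locally a combination of global sections of $\cI$ with smooth coefficients. We use a partition of unity and approximate the coefficients by analytic functions.

For a general $A$ we may assume, by the first remark, that it is supported over a compact subset of the image $O\subset X$ of a small analytic standard chart. We regard $O$ as a closed subset of an open set $\Omega\subset\R^k$. We may assume that $\cT|_O$ is generated by finitely many global sections, with lifts $A_j$ on $U$, and that $A_j(d\rho)=\tau_j\circ\rho$ with $\tau_j$ analytic on $\Omega$. Write $A(d\rho)=h\circ\rho$ with $h$ smooth.

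Let $x\in O$, and expand $A$ in a standard chart centred over $x$, as in Step 1 of Proposition \ref{pro:coherent}. This shows that the Taylor series of $h$ at $x$, modulo the ideal of $Z$, lies in the completion of $\cT_x$. By Whitney's theorem, $h$ lies in the closure of the module generated by the $\tau_j$ and the maps vanishing on $O$. After multiplying by a basic cut-off function, we obtain combinations $A^{(n)}\in\cP$ of the $A_j$, supported over a fixed compact subset of $O$, with $(A-A^{(n)})(d\rho)\to0$.

Over a coordinate domain the map $C\mapsto C(d\rho)$ has closed range. The open mapping theorem and a partition of unity on $U$ therefore give smooth sections $C^{(n)}\to0$ which agree with $A-A^{(n)}$ on the differentials of basic functions. By the second remark $A-A^{(n)}-C^{(n)}\in\cP$. Hence $A\in\cP$.
\end{proof}

\begin{corollary}\label{cor:metric}
Let $C\subset U$ be saturated and closed in $M$. Then $M$ has a complete adapted metric which is analytic on a saturated neighbourhood of $C$.
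\end{corollary}

\begin{proof}
Choose an analytic projectable $A'$ on $U$ with $|A'-g^{-1}|<\frac12$. Let $\chi:M\to[0,1]$ be smooth, basic, supported in $U$ and equal to $1$ near $C$. Then $\chi A'+(1-\chi)g^{-1}$ is projectable. It is dual to a metric which is bi-Lipschitz to $g$, hence complete. Lemma \ref{lem:proj}(2) applies.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:unique}}\label{sec:proof}

Both theorems follow from an extension theorem for adapted analytic structures. We first describe the foliation around a stratum by a map of principal bundles, and then show that analytic structures on such maps extend.

\subsection{Tubes around the strata}
In a linear model let $V^0$ be the space of vectors $v$ for which $\langle\cdot,v\rangle$ is basic, and let $V_1$ be its orthogonal complement. The Euclidean dual metric is projectable, so differentiation along $V^0$ preserves $B$. Hence translations by $V^0$ permute the leaves. The leaves are therefore the sets $\{w\}\times\ell$, where $w\in V^0$ and $\ell$ is a leaf contained in $V_1$.

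Let $d(p)$ be the dimension of the span of the differentials at $p$ of the smooth basic functions. The sets $\Sigma_l=\{d\le l\}$ are closed and saturated. Fix $l$ and put $S=\{d=l\}$. In a standard chart centred on $S$ we have $\dim V^0=l$. There $S$ is given by the vanishing of the $V_1$-component, since the squared norm of this component is basic. So $S$ is a submanifold, $\bar S=\sigma(S)$ is an $l$-manifold, and $S\to\bar S$ is a submersion.

For $p\in S$ with leaf $L$, the common kernel in $T_pM/T_pL$ of the differentials of basic functions is $V_1$ in any such chart. This kernel is a union of equivalence classes, and it maps isomorphically onto the fibre of $\nu S=TM|_S/TS$. We use it to define $\approx$ on $\nu S$. By (M3), for every complete adapted metric the kernel corresponds to the orthogonal complement of $T_pS$. In a standard chart the classes in $\nu S$ are the sets $D\times\{w\}\times\ell$.

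\begin{lemma}\label{lem:tube}
Fix a complete adapted metric. For every sufficiently small continuous function $\e:\bar S\to(0,\infty)$, the map $\exp$ is a diffeomorphism from $\nu^\e S$ onto a saturated open set, and it sends equivalence classes onto leaves.
\end{lemma}

\begin{proof}
Normal geodesics starting near a given point of $S$ realise the distance to $S$ up to a uniform length. By equifocality the same holds over the saturation of that neighbourhood in $S$, because the distance to $S$ is basic. So we can choose $\e$ such that all normal geodesics realise the distance up to length $2\e$. Then $\exp$ is an injective local diffeomorphism on $\nu^\e S$.

By equifocality, equivalent vectors are sent to the same leaf. Conversely, let $p'$ lie in the leaf of $\exp v$. The final velocity of $t\mapsto\exp tv$ has an equivalent vector at $p'$. Following that vector backwards gives $v'\approx v$ with $\exp v'=p'$. Equivalent vectors have the same length, so $v'\in\nu^\e S$.
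\end{proof}

The next construction is made separately on each component of $S$, along which the linear isomorphism type of the partitioned space $V_1$ is constant. Let $H\subset\mathrm{GL}(V_1)$ be the closed subgroup which permutes the leaves, and let $K\subset H$ be the compact normal subgroup which preserves each leaf. The linear isomorphisms $u:V_1\to\nu_pS$ which carry the partition into leaves to the partition given by $\approx$ form a principal $H$-bundle $Q\to S$. Identify $u$ with $u'$ if $uv\approx u'v$ for all $v$, and let
\[q:Q\to\bar Q\]
be the quotient map.

By (M3), $H/K$ acts freely and transitively on the fibres of $\bar Q\to\bar S$. Each standard chart gives a local section of $\bar Q$. If two charts overlap at a point of a leaf, then near that leaf their sections differ by a smooth map to $H/K$. Any two charts meeting the leaf are joined by a chain of such overlaps. So $\bar Q\to\bar S$ is a smooth principal $H/K$-bundle and $q$ is an equivariant submersion. Over a saturated open set with an adapted analytic structure, the same construction makes $Q$, $\bar Q$ and $q$ analytic. There is a converse:

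\begin{lemma}\label{lem:assoc}
Suppose that $Q$ and $\bar Q$ are given compatible structures of analytic principal bundles for which $q$ is analytic. Then each point of $\nu S=Q\times_HV_1$ is the centre of an analytic standard chart for the partition into equivalence classes.
\end{lemma}

\begin{proof}
Choose local analytic coordinates in which $S\to\bar S$ is a projection $D\times D'\to D'$, and choose an analytic section $\zeta$ of $\bar Q$ over $D'$. The frames $u$ with $q(u)$ in the image of $\zeta$ form an analytic principal $K$-bundle. A local analytic section of it trivialises $\nu S$ in such a way that the classes become the sets $D\times\{w\}\times\ell$. Now apply Lemma \ref{lem:slice} to the model $V^0\times V_1$.
\end{proof}

\subsection{Extension of analytic structures}
The next lemma is close to the extension lemma for equivariant submersions in \cite[Section 5]{MT}. We use the following consequence of Grauert's embedding theorem: the analytic sections of an analytic fibre bundle are dense in the Whitney $C^1$-topology. It applies to equivariant maps from an analytic principal $H$-bundle to an analytic $H$-manifold, which are sections of the associated bundle. It also provides invariant analytic metrics on principal bundles.

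\begin{lemma}\label{lem:extend}
Suppose that $Q$, $\bar Q$ and $q$ are analytic over an open set $O\subset\bar S$, and let $C\subset O$ be closed in $\bar S$. Then $Q$ and $\bar Q$ have compatible structures of analytic principal bundles which make $q$ analytic and agree with the given ones over a neighbourhood of $C$.
\end{lemma}

\begin{proof}
Choose open sets with $C\subset O_1$, $\overline{O_1}\subset O_2$ and $\overline{O_2}\subset O$.

We first treat the two bundles separately. Let $P$ be either of them. It has some compatible analytic structure $P^a$, for instance by \cite{Il}. Over $O$, approximate the identity by an equivariant map $\varphi$ which is analytic from the given structure to $P^a$. Take an invariant metric on $P$ and a function $\chi:\bar S\to[0,1]$ supported in $O$ and equal to $1$ on $O_2$. For a close enough approximation,
\[y\mapsto\exp_y\bigl(\chi\cdot\exp_y^{-1}\varphi(y)\bigr)\]
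extends by the identity to an equivariant diffeomorphism of $P$. The pullback of $P^a$ by it agrees with the given structure over $O_2$. So we may assume that both bundles are analytic, and that $q$ is analytic over $O_2$.

Now fix an invariant analytic metric on $Q$. The map
\[(\ker dq)^\perp\to Q\times\bar Q,\qquad (y,\xi)\mapsto(y,q(\exp_y\xi))\]
is an equivariant diffeomorphism between invariant neighbourhoods of the zero section and of the graph of $q$. Let $q'$ be an equivariant analytic map close to $q$. There is a unique small $\xi(y)$ with $q(\exp_y\xi(y))=q'(y)$. The map $\psi(y)=\exp_y\xi(y)$ is an equivariant diffeomorphism close to the identity, and $q\circ\psi=q'$.

By the implicit function theorem, $\psi$ is analytic at $y$ whenever $y$ and $\psi(y)$ both lie over $O_2$. For $q'$ close enough to $q$, it follows that $\psi^{-1}$ is analytic over $O_1$. Push the analytic structure of $Q$ forward by $\psi$. This does not change it over $O_1$, and it makes $q=q'\circ\psi^{-1}$ analytic.
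\end{proof}

\begin{theo}\label{thm:extend}
Let $C\subset U\subset M$ be saturated sets, possibly empty, with $C$ closed and $U$ open. Given an adapted analytic structure on $U$, there is an adapted analytic structure on $M$ which agrees with it near $C$.
\end{theo}

\begin{proof}
We have $\Sigma_{-1}=\emptyset$ and $\Sigma_{\dim M}=M$. By induction it is enough to assume that $C\supset\Sigma_{l-1}$, and to construct the structure on a saturated neighbourhood of the closed set $C\cup\Sigma_l=C\cup S$, where $S=\{d=l\}$.

By Corollary \ref{cor:metric} there is a complete adapted metric which is analytic on a saturated open set $U_1$ with $C\subset U_1\subset U$. We use it for distances and exponential maps. Choose saturated open sets with $C\subset U_3$, $\overline{U_3}\subset U_2$ and $\overline{U_2}\subset U_1$. Apply Lemma \ref{lem:extend} on each component of $S$. By Lemma \ref{lem:assoc} we get an analytic structure on $\nu S$ which has analytic standard charts, and which over $S\cap U_2$ is the one induced by the structure of $U$.

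Choose $\e$ as in Lemma \ref{lem:tube}, so small that
\[\e<\dist(\cdot,M\setminus U_1)\ \text{ on }S\cap\overline{U_2},\qquad \e<\dist(\cdot,U_3)\ \text{ on }S\setminus U_2.\]
Transporting the structure of $\nu^\e S$ by $\exp$ gives an adapted analytic structure on the saturated open set $U'=\exp(\nu^\e S)$.

Let $\exp v\in U'\cap U_3$. By the second inequality the foot point of $v$ lies in $U_2$. By the first, the geodesic defined by $v$ stays in $U_1$, where the metric is analytic. So near $v$ the map $\exp$ is an analytic local diffeomorphism into the given structure of $U$. The two structures therefore agree on $U'\cap U_3$. Together they define an adapted analytic structure on $U'\cup U_3\supset C\cup S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Theorem \ref{thm:extend} with $U=\emptyset$ gives an adapted analytic structure on $M$. In a standard chart the leaf through the centre is $D\times\{0\}$, so all leaves are analytic. By Theorem \ref{thm:approx}(1), $g^{-1}$ is a uniform limit of analytic projectable tensors. Those close to $g^{-1}$ are dual to complete metrics which satisfy the required inequalities, and these metrics are adapted by Lemma \ref{lem:proj}(2). For compact $M$ we use Theorem \ref{thm:approx}(2) instead.
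\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:map}]
Take $\Phi\circ\sigma$, with $\Phi$ as in \eqref{eq:Phi} for $Y=X$. Since $\Phi$ is proper and injective, it is a homeomorphism onto a closed set. This set is a locally finite union of images of closed coordinate balls under an analytic map, so it is subanalytic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
By Lemma \ref{lem:naive} both structures are adapted. Foliate $M\times\R$ by the sets $L\times\{t\}$, and give it the product metric. Use the first structure for $t<\frac12$ and the second for $t>\frac12$, each multiplied by the standard structure of $\R$. By Theorem \ref{thm:extend} there is an adapted analytic structure on $M\times\R$ which agrees with these for $t<\frac13$ and for $t>\frac23$.

The field $\partial_t$ is projectable. Theorem \ref{thm:approx}(1) gives an analytic projectable vector field $\xi$ with $|\xi-\partial_t|<\frac12$. It is bounded, hence complete, and $dt(\xi)>\frac12$. Its flow permutes the leaves. Indeed, on the saturation of a standard chart $\xi(d\rho)=h\circ\rho$ with $h$ smooth, so along every trajectory $\rho$ solves the same ordinary differential equation.

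Define $F_s:M\to M$ by following the trajectory of $(p,0)$ until it reaches $(F_s(p),s)$. The time required is a smooth basic function of $p$. So $(F_s)_{s\in[0,1]}$ is an isotopy of foliated diffeomorphisms with $F_0=\mathrm{id}$. The hypersurfaces $M\times\{0\}$ and $M\times\{1\}$ are analytic and transverse to $\xi$, and they carry the two given structures. Hence $F_1$ is analytic from the first structure to the second.

If $M$ is compact, we use Theorem \ref{thm:approx}(2) to choose $\xi$ $C^\infty$-close to $\partial_t$ on $M\times[-1,2]$. The same construction then gives $F_1$ $C^\infty$-close to the identity.
\end{proof}

\begin{remark} (Non-closed leaves)
Closedness of the leaves is used both for the algebraic models (M1) and for the Hausdorff property of $X$. For an arbitrary singular Riemannian foliation of a complete manifold, the leaf closures form a singular Riemannian foliation by \cite{AR}, and our theorems apply to that foliation. We make no claim about the non-closed leaves themselves.
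\end{remark}

\end{document}
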